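\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\OP}{\mathcal R}

\title{Global synchronization in large networks of\\ noisy Integrate-and-Fire neurons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ leaky Integrate-and-Fire neurons coupled by excitatory kicks of total size $J$. A neuron that has reached its threshold spikes after an exponential time of mean $\beta$. We prove that for $\beta^2\ll J\ll\beta$ the network synchronizes from every initial condition, however large $N$ is. In particular its stationary regime is a collective oscillation, whose frequency we compute. The neurons may be slightly different from one another, and the connections may form an expander of bounded degree. This is a version of the two synchronization conjectures of Peskin with noise and uniform in the size of the network. The scale $\beta^2$ is optimal. The proof compares two large deviation costs. Reaching synchrony is almost free, because an associated system of sticky particles contracts backward in time. Leaving synchrony is costly, because isolated neurons rejoin the population much faster than they escape from it.
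\end{abstract}

\section{Introduction}

This paper concerns the long time behavior of a network of $N$ spiking neurons. Let $\beta,J>0$, let $W=(w_{ij})$ be a stochastic $N\times N$ matrix, and let $\mathbf N^1,\dots,\mathbf N^N$ be independent Poisson measures on $\R_+^2$ with Lebesgue intensity. The potentials $X^i_t\in\R_+$ and the spike counts $n_i(t)$ solve
\begin{equation}\label{eq:network}
\begin{aligned}
X^i_t&=X^i_0+\int_0^t b_i(X^i_u)\,du+J\sum_{j\ne i}w_{ij}\,n_j(t)-\int_0^tX^i_{u-}\,dn_i(u),\\
n_i(t)&=\int_0^t\!\int_{\R_+}\one_{\{z\le f(X^i_{u-})\}}\,\mathbf N^i(du,dz),\qquad f=\beta^{-1}\one_{[1,\infty)}.
\end{aligned}
\end{equation}
Thus neuron $i$ follows the drift $b_i$ up to the threshold $1$, and then waits an exponential time of mean $\beta$ before it spikes. When neuron $j$ spikes, its potential is reset to $0$ and every other neuron $i$ receives the kick $Jw_{ij}$. The drifts $b_i$ are all close to one decreasing function $b$, which models the leak.

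\subsubsection*{Associated mean-field equation}
For $b_i=b$ and $w_{ij}=1/N$, the mean-field equation of \eqref{eq:network} is
\begin{equation}\label{eq:MV}
X_t=X_0+\int_0^t\big[b(X_u)+J\,\E f(X_u)\big]du-\int_0^t\!\int_{\R_+}X_{u-}\one_{\{z\le f(X_{u-})\}}\,\mathbf N(du,dz).
\end{equation}
Cormier, Tanr\'e and Veltz \cite{CTV2} give spectral conditions under which equations of this type have periodic solutions, created by a Hopf bifurcation. They check these conditions for the above step rate and a linear drift, at points where $J$ is of order $\beta^2$. Their theorem describes a neighborhood of an equilibrium of the limit equation. Their simulations suggest much more: a finite network, started far from any particular solution, settles into a large oscillation.

A finite network is typically ergodic \cite{DO}, so its law cannot oscillate. The question is therefore what a typical trajectory looks like after a long time. It cannot be decided by a local analysis, since \eqref{eq:MV} may have several attractors and the network eventually visits all of them. We answer it in the regime $\beta^2\ll J\ll\beta$, for every leaky drift $b$.

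\subsubsection*{Literature}
Peskin \cite{Peskin} conjectured that identical leaky pulse-coupled oscillators always synchronize, and that this persists when they are not quite identical. Mirollo and Strogatz \cite{MS} proved the first statement for each $N$ and almost every initial condition. Non-identical oscillators without leak are treated in \cite{SU}, and the limit $N=\infty$ in \cite{MaS,CDRZ}. All these results are for deterministic dynamics. Noise changes the problem: it disperses the groups that have formed, and it may stabilize the asynchronous state. This competition was analyzed formally by Kuramoto \cite{Kur} and by Abbott and van Vreeswijk \cite{AvV}. The averaged interaction $\Gamma$ used below goes back to \cite{Kur}. Oscillations in sparse networks are studied numerically in \cite{LOPT}.

For stochastic neurons with a smooth rate $f$, the mean-field limit is established in \cite{DGLP,FL}. Results on long times include convergence to equilibrium for weak interactions \cite{CTV1}, local stability of equilibria \cite{Cor,CLS}, and metastability near an equilibrium \cite{LM}. Particle systems near a given stable periodic solution are studied in \cite{LP} for interacting diffusions. In \cite{Loc}, large deviations are used to locate the invariant measure of a finite-dimensional diffusion approximating oscillating Hawkes processes. We know of no earlier proof that large networks of noisy Integrate-and-Fire neurons oscillate from arbitrary initial conditions.

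Three known ideas enter the proof. The comparison of entrance and exit costs is that of Freidlin and Wentzell \cite{FW}. The leak is known to make the deterministic dynamics expanding \cite{MS,MaS}; we use this backward in time and through collisions, which gives an estimate independent of $N$. The $L^2$ stability of sticky particles by monotonicity is classical, see \cite{NS}.

\subsubsection*{Regularity of the drift}
\begin{assumption}\label{as:b}
The function $b\in\mathcal C^1([0,1])$ satisfies $b>0$, $b'<0$ and $\int_0^1dx/b(x)=1$. The drifts $b_i:\R_+\to\R$ are Lipschitz.
\end{assumption}
The integral condition only fixes the unit of time. We measure the heterogeneity of the neurons and of the connections by
\[
\eta:=J^{-1}\max_i\sup_{[0,1]}|b_i-b|,\qquad \varrho:=\|W-\Pi\|_{\ell^2\to\ell^2},
\]
where all entries of $\Pi$ equal $1/N$. The network behind \eqref{eq:MV} has $\eta=\varrho=0$.

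\subsubsection*{Phases and order parameter}
Define the phase $\theta$ and the phase response $Z:[0,1]\to\R_+$ by
\[
\theta(x):=\int_0^{x\wedge1}\frac{dy}{b(y)},\qquad Z(\theta(x)):=\frac1{b(x)}\quad(0\le x\le1).
\]
By Assumption~\ref{as:b}, $Z$ is $\mathcal C^1$ and increasing. We set
\[
a:=\min Z'>0,\qquad \Delta:=Z(1)-Z(0),\qquad \bar Z:=\frac{Z(0)+Z(1)}2,\qquad \omega:=\frac1{1+\beta}+J\bar Z .
\]
We write $\{u\}$ for the fractional part of $u$ and $\|u\|$ for its distance to $\Z$. Distances between phases are taken modulo $1$. The order parameter is
\[
\OP(t):=\frac1N\sum_{j=1}^Ne^{2\pi\ii\,\theta(X^j_t)} .
\]

Section~\ref{sec:main} states the results and outlines the argument. Section~\ref{sec:proof} contains the proofs. Section~\ref{sec:example} treats the linear drift.

\section{Assumptions and main result}\label{sec:main}

\begin{definition}
The network \emph{$\delta$-oscillates} on a time interval $I$ if, for all $t,t'\in I$ with $|t-t'|\le1/J$,
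\[
|\OP(t)|\ge1-\delta\qquad\text{and}\qquad\big|\OP(t')-e^{2\pi\ii\omega(t'-t)}\OP(t)\big|\le\delta .
\]
\end{definition}
For small $\delta$, this says that most neurons have nearly the same phase, and that this phase rotates at frequency $\omega$. The population then fires in sharp and regular volleys. The relevant ratio of coupling to noise is
\[
\Lambda:=J/\beta^2 .
\]

\begin{assumption}\label{as:regime}
For a given $\eps_0>0$,
\[
\beta^2/\eps_0\le J\le\eps_0\beta,\qquad N\ge1/\eps_0,\qquad\eta\le\eps_0,\qquad\varrho\le e^{-\Lambda}.
\]
\end{assumption}
No condition relates $N$ to $\beta$ or $J$. In particular one may fix $\beta,J$ and let $N\to\infty$.

\begin{theorem}\label{th:main}
Grant Assumption~\ref{as:b} and let $\delta>0$. There is $c\in(0,1)$, depending only on $b$ and $\delta$, with the following property. For every $\kappa\in(0,c]$ there are $\eps_0,r>0$, depending only on $b,\delta,\kappa$, such that under Assumption~\ref{as:regime}:
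\begin{enumerate}
\item For every initial condition and every $t\ge J^{-1}e^{\kappa\Lambda N}$,
\[
\PP\big(\text{the network $\delta$-oscillates on }[t,\,t+J^{-1}e^{c\Lambda N}]\big)\ge1-e^{-c\Lambda N}.
\]
\item For every $\vartheta\in(\R/\Z)^N$ there is $\vartheta'\in(\R/\Z)^N$, with $\max_i\|\vartheta_i-\vartheta_i'\|\le\kappa$, such that the following holds. If $\|\theta(X^i_0)-\vartheta'_i\|\le r$ for all but $rN$ neurons, then with probability at least $1-e^{-r\Lambda N}$ the network $\delta$-oscillates on
\[
\big[(aJ)^{-1}\log(1/\kappa),\ J^{-1}e^{c\Lambda N}\big].
\]
\end{enumerate}
\end{theorem}

The first statement has no exceptional initial condition. The second says that every configuration is close to a ball, of radius independent of $N$, from which synchrony is reached in a time independent of $N$.

The truncated potentials $(X^i\wedge1)_i$ form a Markov process on $[0,1]^N$. For given waiting times, their value at a fixed time is almost surely continuous in the initial condition. The process is thus Feller and has an invariant probability measure.

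\begin{corollary}\label{cor:stat}
In the setting of Theorem~\ref{th:main}, start the network from any invariant probability measure. Then it $\delta$-oscillates on $[0,J^{-1}e^{c\Lambda N}]$ with probability at least $1-e^{-c\Lambda N}$. Moreover, for $0\le t\le1/J$,
\[
|\E\OP(0)|\le\tfrac\delta2+e^{-c\Lambda N},\qquad
\Big|\E\big[\OP(t)\overline{\OP(0)}\big]-e^{2\pi\ii\omega t}\Big|\le3\delta+2e^{-c\Lambda N}.
\]
\end{corollary}
\begin{proof}
The first claim follows from Theorem~\ref{th:main} by stationarity, and it implies the bound on the correlation. For the mean, write $2\E\OP(0)=\E[\OP(0)+\OP(1/(2\omega))]$.
\end{proof}

So for small $\delta$ the variance of $\OP$ stays close to $1$ as $N\to\infty$. The stationary empirical measure has no deterministic limit. In particular, it does not converge to an equilibrium of \eqref{eq:MV}.

The lower bound on $J$ in Assumption~\ref{as:regime} is of the right order.

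\begin{proposition}\label{prop:async}
Grant Assumption~\ref{as:b} and let $\delta\in(0,1)$. There is $\eps_0>0$ such that, if $\beta\le\eps_0$, $J\le\eps_0\beta^2$ and $\eta\le1$, then for all $N$, all $W$, all initial conditions and all $t\ge1/(\delta\beta^2)$,
\[
\E|\OP(t)|\le\delta+N^{-1/2}.
\]
\end{proposition}

\begin{remark}
Three questions are left open. We do not treat couplings $J$ of order $\beta$ or larger, for which the averaging below does not apply. We do not know whether the time in the first part of Theorem~\ref{th:main} can be made subexponential in $N$. Finally, we do not prove that the stationary network converges, as $N\to\infty$, to an exactly periodic solution of \eqref{eq:MV}.
\end{remark}

Here is the plan of the proof. Let
\[
\Gamma(u):=Z(\{u\})\ \text{ for }u\notin\Z,\qquad \Gamma(u):=\bar Z\ \text{ for }u\in\Z .
\]
In a rotating frame and in the slow time $s=Jt$, the phases are close to a solution of
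\begin{equation}\label{eq:controlled}
\dot y_i=\dot\sigma_i+\frac1N\sum_{j=1}^N\Gamma(y_i-y_j),
\end{equation}
where $\sigma_i$ is the accumulated noise of neuron $i$. A given path $\sigma_i$ has probability roughly $\exp(-\frac\Lambda2\int\dot\sigma_i^2)$.

In Section~\ref{sec:sticky} we show that, for $\sigma=0$, any configuration can be moved by at most $e^{-aL}$ so that it is synchronized at time $L$. Sections~\ref{sec:noise} and~\ref{sec:comparison} justify \eqref{eq:controlled} at the level of large deviations. The delicate point is that $\Gamma$ jumps at $0$, exactly where the neurons accumulate, and that a neuron above threshold does not feel the kicks. Section~\ref{sec:entry} deduces that synchrony is reached with probability at least $e^{-\kappa\Lambda N}$, with $\kappa$ arbitrarily small.

Section~\ref{sec:trap} shows that synchrony is lost with probability at most $e^{-c\Lambda N}$. This does not follow from \eqref{eq:controlled} on bounded time intervals, because neurons can stay near an unstable position away from the main group and slowly accumulate there. We rule this out by comparing, neuron by neuron, the probability of leaving the group with the probability of returning to it.

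\section{Proof of Theorem~\ref{th:main}}\label{sec:proof}

Constants $C$ and those implicit in $O(\cdot)$ depend only on $b$. Constants $C_L$ depend only on $b$ and $L$. The precisions $\eps,\eps',\delta$ are always smaller than a constant depending on $b$. Up to Section~\ref{sec:end}, we grant Assumption~\ref{as:regime}, and each statement holds \emph{provided $\eps_0$ is small enough}, depending on $b$ and on the numbers $L,\eps,\delta,\dots$ fixed in it. We write $o(1)$ for a deterministic bound that tends to $0$ with $\eps_0$ when these numbers are fixed. Note that $1/\Lambda$, $J/\beta$, $\beta$, $\eta$, $\varrho$ and $1/N$ are all $o(1)$.

\subsection{Preliminaries}

Since $b_i(1)>0$, a neuron that reaches the threshold stays above it until it spikes. We say that neuron $i$ is \emph{waiting} at time $t$ if $X^i_{t-}\ge1$. Its successive waiting times are $\beta\xi_{i,1},\beta\xi_{i,2},\dots$, where the $\xi_{i,k}$ are independent standard exponential variables. The dynamics is a deterministic function of the initial condition and of this array. By the lack of memory of the exponential law, we may draw a new independent array whenever we restart the process. We always do so, and we include the whole of the earlier arrays in the past.

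\begin{lemma}\label{lem:isi}
Two spikes of the same neuron are at least $1/2$ apart.
\end{lemma}
\begin{proof}
Consider the first violation. Between the two spikes in question every other neuron fires at most once, so the kicks received add up to at most $J$. The phase therefore increases by at most $\frac12+CJ<1$, which is impossible.
\end{proof}

The lifted phase $\Theta_i(t):=n_i(t)+\theta(X^i_t)$ is continuous at the spikes of $i$, and equals $k$ at the $k$-th one. It is constant while $i$ waits. Otherwise it increases at speed $1+O(\eta J)$, and it jumps when kicks arrive. Let $A_i(t)\le CJ(t+1)$ be the sum of these jumps, and let
\[
S_i(n):=\beta\sum_{k\le n}(1-\xi_{i,k}).
\]
The time spent waiting in $[0,t]$ equals $\beta n_i(t)-S_i^*(t)+O(\beta)$, where $S^*_i(t)$ lies between $S_i(n_i(t))$ and $S_i(n_i(t)+1)$. Since $|n_i(t)-\Theta_i(t)+\Theta_i(0)|\le1$, we obtain
\begin{equation}\label{eq:identity}
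(1+\beta)\big(\Theta_i(t)-\Theta_i(0)\big)=t+A_i(t)+S_i^*(t)+O(\beta+\eta Jt).
\end{equation}
The phase in the rotating frame and in slow time is
\[
\psi_i(s):=\Theta_i(s/J)-\frac{s}{J(1+\beta)} .
\]

We first remove the dependence on $W$. Put
\[
z_i(t):=Z\big(\theta(X^i_{t-})\big)\one_{\{X^i_{t-}<1\}},\qquad \bar n:=\frac1N\sum_jn_j,\qquad \bar A_i(t):=J\int_0^tz_i\,d\bar n .
\]
Given a horizon $L$ and a precision $\eps$, neuron $i$ is called \emph{typical} if $|A_i-\bar A_i|\le\eps$ on $[0,L/J]$.

\begin{lemma}\label{lem:typical}
At most $C_L\eps^{-1}e^{-\Lambda/2}N$ neurons are not typical. In particular, at most $\eps N/4$ neurons are not typical.
\end{lemma}
\begin{proof}
Let $m_i:=\sum_jw_{ij}n_j$. Each kick has size $h\le J(\varrho+1/N)$. It changes the phase by $hz_i+O(h^2)$, unless it brings the neuron across the threshold. In that case the error is $O(h)$, and this happens at most once per spike of $i$. Also $z_i=0$ at the spikes of $i$. Hence $A_i=J\int z_i\,dm_i+o(1)$ on $[0,L/J]$.

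Fix an integer $k$. On $(k,k+1]$, count the spikes from time $k$ only, and let $d_i(k):=\sup|m_i-\bar n|$ on this interval. By Lemma~\ref{lem:isi}, $z_i$ has total variation at most $C$ there. Integration by parts gives
\[
|A_i-\bar A_i|\le o(1)+CJ\sum_{k\le L/J}d_i(k)\qquad\text{on }[0,L/J].
\]
If $\varrho=0$ then $d_i=0$. Otherwise, each count is at most $2$, so $N^{-1}\sum_i|m_i(t)-\bar n(t)|\le2\varrho$ for every $t$, and likewise for left limits. Cut the interval at $O(\varrho^{-1/2})$ points so that $\bar n$ increases by at most $\sqrt\varrho$ strictly between consecutive points. By monotonicity, $d_i(k)$ is at most $\sqrt\varrho$ plus the sum of the values and left limits of $|m_i-\bar n|$ at these points. Thus $N^{-1}\sum_id_i(k)\le C\sqrt\varrho$. We conclude by Markov's inequality and $\varrho\le e^{-\Lambda}$.
\end{proof}

\subsection{The sticky system}\label{sec:sticky}

A \emph{solution} of \eqref{eq:controlled} is a Lipschitz path satisfying it for almost every $s$. It is \emph{free} if $\sigma=0$. The \emph{clusters} of $y\in\R^N$ are the classes of the relation $y_i-y_j\in\Z$. Suppose there are $M$ clusters, containing fractions $\mu_1,\dots,\mu_M$ of the neurons, at positions $Y_1<\dots<Y_M<Y_1+1$. Extend these by $Y_{p+M}=Y_p+1$ and $\mu_{p+M}=\mu_p$. While the clusters are unchanged, the free equation reads
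\begin{equation}\label{eq:clusters}
\dot Y_p=\mu_p\bar Z+\sum_{q=p-M+1}^{p-1}\mu_qZ(Y_p-Y_q).
\end{equation}
We solve this Lipschitz system until some clusters meet, merge them, and continue. This defines a free solution from any initial point, called the \emph{sticky evolution}.

\begin{lemma}\label{lem:compress}
If all the $y_i(0)$ lie, modulo $1$, in an arc of length $\delta$, then the sticky evolution has a single cluster at time $4\delta/\Delta$.
\end{lemma}
\begin{proof}
As long as $M\ge2$ and $Y_M-Y_1\le\delta$, equation \eqref{eq:clusters} gives
\[
\dot Y_M-\dot Y_1=-\tfrac\Delta2(2-\mu_1-\mu_M)+O(\delta)\le-\Delta/4 .\qedhere
\]
\end{proof}

The next result is the source of the global statement. It is uniform in $N$.

\begin{proposition}\label{prop:backward}
For every $y^0\in\R^N$ and $L>0$ there is a free solution $\tilde y$ on $[0,L]$ such that $\tilde y(L)$ has a single cluster and $\max_i|\tilde y_i(0)-y^0_i|\le e^{-aL}$.
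\end{proposition}
\begin{proof}
Let $y$ be the sticky evolution of $y^0$. We may assume that $y(L)$ has at least two clusters. We construct $\tilde y=y+\tau$ backward in time, with $\tau$ constant on each cluster of $y$.

\emph{Step 1: construction.} Extend $Z$ to a Lipschitz function on $\R$. For any solution of \eqref{eq:clusters} with $M\ge2$, the gap $G_p=Y_{p+1}-Y_p$ satisfies
\begin{align*}
\dot G_p&=\mu_p\big(Z(G_p)-\bar Z\big)+\mu_{p+1}\big(\bar Z-Z(1-G_p)\big)+O(|G_p|)\\
&=-\tfrac\Delta2(\mu_p+\mu_{p+1})+O(|G_p|).
\end{align*}
So if all gaps are nonnegative at some time, they are all positive at every earlier time.

At time $L$, put $\tilde Y_1=\dots=\tilde Y_M=0$, that is, $\tau_p=-Y_p(L)$. Solve \eqref{eq:clusters} backward, with the masses of the clusters of $y$, down to the last merging time of $y$. There, split the clusters of $\tilde y$ exactly as those of $y$ split in reversed time, leaving $\tau$ unchanged. The new gaps are zero and the others are nonnegative. Continue with the finer system \eqref{eq:clusters}, and so on down to time $0$. Except at finitely many times, the gaps of $\tilde y$ are positive and $\tilde y$ has the same clusters as $y$. Hence $\tilde y$ is a free solution.

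\emph{Step 2: contraction.} Between merging times,
\[
\dot\tau_p=\sum_{q=1}^M\mu_qc_{pq}(\tau_p-\tau_q)\qquad\text{with }c_{pq}\ge a,
\]
because the arguments of $Z$ in \eqref{eq:clusters} lie in $[0,1]$ for both solutions. Let $\bar\tau=\sum_q\mu_q\tau_q$. Then $\dot\tau_p\ge a(\tau_p-\bar\tau)$ when $\tau_p$ is maximal, and $\dot\tau_p\le a(\tau_p-\bar\tau)$ when $\tau_p$ is minimal. The function $\max\tau-\min\tau$ is continuous at merging times, so it grows at least like $e^{as}$. It is less than $1$ at time $L$, hence at most $e^{-aL}$ at time $0$. It remains to subtract a common constant from all coordinates of $\tilde y$.
\end{proof}

\subsection{Estimates on the noise}\label{sec:noise}

Let $K:=1+Z(1)$. A path $\sigma:\R_+\to\R$ is \emph{admissible} if it is $K$-Lipschitz and $\sigma(0)=0$. Given a horizon $L$, we say that neuron $i$ \emph{follows $\sigma$ within $\eps$} if
\[
\max_{n\le4L/J}|S_i(n)-\sigma(Jn)|\le\eps .
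\]
These events are independent for different neurons.

\begin{lemma}\label{lem:follow}
Fix $L$ and $\eps$. For every admissible $\sigma$,
\begin{align}
\PP(i\text{ does not follow $0$ within }\eps)&\le\exp\big(-\eps^2\Lambda/(17L)\big),\label{eq:upper}\\
\PP(i\text{ follows $\sigma$ within }\eps)&\ge\exp\Big(-2\Lambda\int_0^{4L}\dot\sigma^2-2\Big).\label{eq:lower}
\end{align}
\end{lemma}
\begin{proof}
For $|x|\le1/2$ we have $\log\E e^{x(1-\xi)}=x-\log(1+x)\le x^2$. Doob's inequality with $x=\pm\eps J/(8L\beta)$ bounds the probability in \eqref{eq:upper} by $2\exp(-\eps^2\Lambda/(16L))$. This gives \eqref{eq:upper} since $\Lambda$ is large.

Let $Q$ be the law under which the $\xi_{i,k}$, $k\le4L/J$, are independent and exponential with means $1+x_k$, where
\[
x_k=-\frac{\sigma(Jk)-\sigma(Jk-J)}\beta=o(1).
\]
Its relative entropy is $H=\sum_k(x_k-\log(1+x_k))\le\Lambda\int_0^{4L}\dot\sigma^2$. Under $Q$, $S_i(n)-\sigma(Jn)$ is a centered martingale with variance at most $9L/\Lambda$. So the event $E$ in \eqref{eq:lower} has $Q(E)\ge1/2$. The entropy inequality $Q(E)\log(1/\PP(E))\le H+\log2$ gives \eqref{eq:lower}.
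\end{proof}

We now bound the number of kicks lost on waiting neurons. Given $L$ and $\eps$, cut $[0,L/J]$ into \emph{blocks} of equal length $\ell\in[\eps^{-3},2\eps^{-3}]$. In a given block, let $D_{ij}$ be the number of spikes of $j$ at which $i$ is waiting. Let $\mathcal D$ be the average over the blocks of
\[
D:=\frac1{N^2\ell}\sum_{i,j}D_{ij}.
\]

\begin{lemma}\label{lem:dead}
We have $\PP(\mathcal D>\eps)\le e^{-\Lambda N}$.
\end{lemma}
\begin{proof}
Consider a block starting at $t_0$, and condition on the trajectory up to $t_0$. Let $\beta\zeta_{i,1},\beta\zeta_{i,2},\dots$ be the waiting times of $i$ counted from $t_0$. The $\zeta_{i,k}$ are independent standard exponentials. Put $m=\lceil2\ell\rceil+2$ and
\[
T_{i,k}:=t_0+k-\theta(X^i_{t_0})+\beta\sum_{l\le k}\zeta_{i,l},\qquad k\le m .
\]
Within the block, the kicks and the heterogeneity shift each event by $O(J\ell)$, which is at most $\beta$. So the $k$-th spike of $i$ is within $\beta$ of $T_{i,k}$, and the $k$-th waiting period is contained in $[T_{i,k}-\beta\zeta_{i,k}-\beta,\,T_{i,k}+\beta]$. Therefore
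\[
D_{ij}\le\tilde D_{ij}:=\#\Big\{k'\le m:\ T_{j,k'}\in\bigcup_{k\le m}\big[T_{i,k}-\beta\zeta_{i,k}-2\beta,\ T_{i,k}+2\beta\big]\Big\}.
\]

Let $i\ne j$. Outside an event of probability at most $8\beta m$, both $\beta\sum_{l\le m}\zeta_{i,l}$ and $\beta\sum_{l\le m}\zeta_{j,l}$ are at most $1/4$. Then only the indices with $|k-k'|\le1$ can contribute. The density of a sum of $k'$ standard exponentials is at most $k'^{-1/2}$. Conditioning on the variables of neuron $i$, we get
\[
\E\tilde D_{ij}\le8\beta m^2+15\sum_{k'\le m}k'^{-1/2}\le C\sqrt\ell .
\]
Hence $\tilde D:=(N^2\ell)^{-1}\sum_{i,j}\tilde D_{ij}$ has mean at most $C\ell^{-1/2}+C/N\le\eps/2$.

The variable $\tilde D$ is a function of the $N$ independent rows $(\zeta_{i,k})_k$, and changing one row changes it by at most $C/N$. The bounded differences inequality \cite{McD} gives, for $x\ge0$,
\[
\E\big[e^{xD}\,\big|\,\text{trajectory up to }t_0\big]\le\exp\big(x\eps/2+Cx^2/N\big).
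\]
We iterate over the $L/(J\ell)$ blocks and optimize in $x$. This yields
\[
\PP(\mathcal D>\eps)\le\exp\Big(-\frac{\eps^2NL}{CJ\ell}\Big).
\]
Finally, $1/J=\Lambda(\beta/J)^2\ge\Lambda/\eps_0^2$.
\end{proof}

Let $\mathcal G(L,\eps)$ be the event that $\mathcal D\le\eps$ and that at most $\eps N/4$ neurons fail to follow $0$ within $\eps$. By Lemma~\ref{lem:dead}, \eqref{eq:upper} and a union bound over sets of neurons,
\begin{equation}\label{eq:good}
\PP\big(\mathcal G(L,\eps)^c\big)\le e^{-\Lambda N}+2^Ne^{-\eps^3\Lambda N/(68L)}\le e^{-c(L,\eps)\Lambda N}
\end{equation}
for some $c(L,\eps)>0$ depending only on $L$ and $\eps$.

\subsection{Comparison with the averaged dynamics}\label{sec:comparison}

All statements in this section are pathwise. Fix $L$ and $\eps$. Let $a_i(s)$ be the piecewise affine function that equals $\bar A_i(s/J)$ when $s/J$ is an endpoint of a block. In each block,
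\begin{equation}\label{eq:g}
\dot a_i=\frac1N\sum_jg_{ij},\qquad g_{ij}:=\frac1\ell\int_{\text{block}}z_i\,dn_j\in[0,C].
\end{equation}
To a neuron $i$ following an admissible path $\sigma_i$ we associate the Lipschitz function
\[
\hat\psi_i(s):=\psi_i(0)+\sigma_i(s)+a_i(s).
\]

\begin{lemma}\label{lem:hat}
If $i$ is typical and follows $\sigma_i$ within $\eps'\ge\eps$, then $|\psi_i-\hat\psi_i|\le3\eps'$ on $[0,L]$.
\end{lemma}
\begin{proof}
Let $t=s/J$. By Lemma~\ref{lem:isi}, $n_i(t)+1\le4L/J$, so $|S^*_i(t)|\le C_L$. Then \eqref{eq:identity} gives $Jn_i(t)=s+o(1)$, and thus $|S_i^*(t)-\sigma_i(s)|\le\eps'+o(1)$. Using \eqref{eq:identity} again,
\[
\psi_i(s)-\psi_i(0)=A_i(t)+S_i^*(t)+o(1).
\]
Finally $|A_i(t)-a_i(s)|\le\eps+CJ\ell=\eps+o(1)$.
\end{proof}

To handle the jump of $\Gamma$, write
\[
\Gamma=F-\Delta\,\mathsf k,\qquad \mathsf k(u):=\tfrac12\big(\lfloor u\rfloor+\lceil u\rceil\big).
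\]
The function $\mathsf k$ is odd and nondecreasing. The function $F$ is Lipschitz on $\R$, and $F(p)=\bar Z+\Delta p$ for $p\in\Z$.

\begin{lemma}\label{lem:pair}
Let $i,j$ be typical neurons following admissible paths within $\eps'\ge\eps$ and $\eps$ respectively. Fix $s$ with $s/J$ in a given block, and let $u=\hat\psi_i(s)-\hat\psi_j(s)$.
\begin{enumerate}
\item If $\|u\|>7\eps'$, then $g_{ij}=\Gamma(u)+O(\eps')$.
\item If $\eps'=\eps$, there are numbers $k_{ij}=-k_{ji}$ with $\mathsf k(u-8\eps)\le k_{ij}\le\mathsf k(u+8\eps)$ and
\[
g_{ij}=F(u)-\Delta k_{ij}+O(\eps+D_{ij}/\ell).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:hat} and $J\ell=o(1)$, we have $|\Theta_i-\Theta_j-u|\le7\eps'$ throughout the block. Moreover $\Theta_j$ increases by $\ell+O(1)$ over the block, so $j$ spikes $\ell+O(1)$ times. At these spikes $\Theta_j$ is an integer.

If $\|u\|>7\eps'$, then at each spike of $j$ neuron $i$ is not waiting, and its phase is $\{u\}+O(\eps')$. This proves the first claim. It also proves the second one in this case, with $k_{ij}=\mathsf k(u)$.

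Now let $\eps'=\eps$ and $|u-p|\le7\eps$ with $p\in\Z$. If $i=j$, then $D_{ii}=\ell+O(1)$ and we take $k_{ii}=0$. Otherwise, pair the $k$-th spike of $j$ with the $(k+p)$-th spike of $i$. Since $|n_i-n_j-p|\le2$ in the block, all but $O(1)$ of the spikes of these two neurons in the block belong to pairs contained in it. Just before the $k$-th spike of $j$ we have $|\Theta_i-k-p|\le14\eps$. There are two cases.
\begin{itemize}
\item If $i$ is the first of the pair to spike, then $z_i=Z(0)+O(\eps)$.
\item If $j$ is first, then $z_i=Z(1)+O(\eps)$, unless $i$ is waiting.
\end{itemize}
Let $\pi_{ij}$ be the proportion of the pairs in which $j$ is first. Then $\pi_{ij}+\pi_{ji}=1$ and
\[
g_{ij}=Z(0)+\Delta\pi_{ij}+O(\eps+D_{ij}/\ell).
\]
The numbers $k_{ij}=p+\frac12-\pi_{ij}$ have the required properties.
\end{proof}

\begin{proposition}\label{prop:stability}
Let $y$ solve \eqref{eq:controlled} on $[0,L]$ with admissible paths $\sigma_i$. Let $G$ be a set of at least $(1-\eps)N$ typical neurons such that each $i\in G$ follows $\sigma_i$ within $\eps$ and satisfies $|\psi_i(0)-y_i(0)|\le\eps$. Assume that $\mathcal D\le\eps$. Then, for a number
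\[
\gamma=\gamma(L,\eps)=C_L\eps^{1/3}\ge\eps
\]
and for each $s\le L$, all but $\gamma N$ neurons belong to $G$ and have both $\psi_i(s)$ and $\hat\psi_i(s)$ within $\gamma$ of $y_i(s)$.
\end{proposition}
\begin{proof}
For $i\in G$ let $e_i=\hat\psi_i-y_i$. Then $|e_i|\le C_L$. For $i,j\in G$ write $u_{ij}=\hat\psi_i-\hat\psi_j$ and $u^*_{ij}=y_i-y_j$, so that $u_{ij}-u^*_{ij}=e_i-e_j$. By \eqref{eq:g} and Lemma~\ref{lem:pair},
\[
\dot e_i=\frac1N\sum_{j\in G}\Big[F(u_{ij})-F(u^*_{ij})-\Delta\big(k_{ij}-\mathsf k(u^*_{ij})\big)+O(D_{ij}/\ell)\Big]+O(\eps).
\]
By antisymmetry,
\[
\sum_{i,j\in G}e_i\big(k_{ij}-\mathsf k(u^*_{ij})\big)=\frac12\sum_{i,j\in G}(u_{ij}-u^*_{ij})\big(k_{ij}-\mathsf k(u^*_{ij})\big).
\]
If $|u_{ij}-u_{ij}^*|>8\eps$, the corresponding term on the right is nonnegative, because $\mathsf k$ is nondecreasing. Otherwise $|k_{ij}-\mathsf k(u^*_{ij})|\le1$ and the term is at least $-8\eps$. Hence $V=N^{-1}\sum_{i\in G}e_i^2$ satisfies
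\[
\dot V\le CV+C_L(\eps+D),
\]
where $D$ refers to the current block. We have $V(0)\le\eps^2$ and $\int_0^LD\,ds=L\mathcal D\le L\eps$. Gr\"onwall's lemma gives $V\le C_L\eps$. So at most $C_L\eps^{1/3}N$ neurons of $G$ have $|e_i(s)|>\eps^{1/3}$, and Lemma~\ref{lem:hat} concludes.
\end{proof}

When the population forms one group, we can also follow individual neurons.

\begin{lemma}\label{lem:single}
Assume that all but $\eps N/4$ initial phases are within $\eps$ of a point $\phi$, and that $\mathcal G(L,\eps)$ holds. Then, for each $s\le L$, all but $\gamma N$ neurons satisfy $\|\psi_j(s)-\phi-\bar Zs\|\le\gamma$.

Moreover, let $i$ be a typical neuron following an admissible $\sigma$ within $\eps'\ge\gamma$, and put $x(s)=\hat\psi_i(s)-\phi-\bar Zs$. For almost every $s$ such that $\|x(s)\|>8\eps'$,
\begin{equation}\label{eq:single}
\big|\dot x-\dot\sigma-\Gamma(x)+\bar Z\big|\le C_1\eps',
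\end{equation}
where $C_1$ depends only on $b$.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop:stability} to the free solution $y_j(s)=\phi+p_j+\bar Zs$, with suitable integers $p_j$. The set $G$ consists of the typical neurons that start within $\eps$ of $\phi$ and follow $0$ within $\eps$. This gives the first claim.

For all but $\gamma N$ indices $j$, we have $j\in G$ and $u=\hat\psi_i(s)-\hat\psi_j(s)$ is within $\gamma$ of $x(s)$ modulo $1$. Then $\|u\|>7\eps'$, and Lemma~\ref{lem:pair} gives $g_{ij}=\Gamma(x)+O(\eps')$. We sum over $j$ in \eqref{eq:g}.
\end{proof}

\subsection{Reaching synchrony}\label{sec:entry}

Fix $\delta$. For a configuration of the network, let $B$ be the smallest number of phases lying outside a closed arc of length $\delta$.

\begin{proposition}\label{prop:entry}
Let $v,\kappa\in(0,1)$.
\begin{enumerate}
\item There is $L'$, depending only on $b$ and $\kappa$, such that from any initial condition we have $B\le vN/2$ at time $L'/J$ with probability at least $e^{-\kappa\Lambda N/3}$.
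\item There is $r>0$, depending only on $b,\delta,v,\kappa$, with the following property. Every $\vartheta\in(\R/\Z)^N$ is within $\kappa$, in each coordinate, of some $\vartheta'$ such that, if all but $rN$ initial phases are within $r$ of those of $\vartheta'$, then $B\le vN/2$ at time $(aJ)^{-1}\log(1/\kappa)$ with probability at least $1-e^{-r\Lambda N}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $h=\kappa/(12K^2)$ and $L'=h+a^{-1}\log(1/h)$. Proposition~\ref{prop:backward} gives a free solution $\tilde y$ that starts within $h$ of $\psi(0)$ and has a single cluster at time $L'-h$. Let $y$ go from $\psi(0)$ to $\tilde y(0)$ at constant speed during $[0,h]$, and set $y(s)=\tilde y(s-h)$ afterwards. Then $y$ solves \eqref{eq:controlled} for paths $\sigma_i$ with $|\dot\sigma_i|\le K$ on $[0,h]$ and $\dot\sigma_i=0$ after $h$.

Choose $\eps$ with $\gamma(L',\eps)\le\min(v,\delta)/2$. By \eqref{eq:lower}, independence and Lemma~\ref{lem:dead}, the event that every neuron $i$ follows $\sigma_i$ within $\eps$ and that $\mathcal D\le\eps$ has probability at least
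\[
\exp\big(-N(2K^2h\Lambda+2)\big)-e^{-\Lambda N}\ge e^{-\kappa\Lambda N/3}.
\]
On this event, Proposition~\ref{prop:stability} with $G$ the set of typical neurons gives $B\le vN/2$ at time $L'/J$.

For the second claim, let $L=a^{-1}\log(1/\kappa)$. Apply Proposition~\ref{prop:backward} to a lift of $\vartheta$, and let $\vartheta'=\tilde y(0)$ modulo $1$. Choose $\eps$ with $\gamma(L,\eps)\le\min(v,\delta)/2$, and put $r=\min(\eps/4,c(L,\eps))$. On $\mathcal G(L,\eps)$, Proposition~\ref{prop:stability} applies to $\tilde y$, after shifting its coordinates by integers. We conclude by \eqref{eq:good}.
\end{proof}

\subsection{Persistence of synchrony}\label{sec:trap}

\begin{proposition}\label{prop:trap}
There are $v,c_*\in(0,1)$, depending only on $b$ and $\delta$, with the following property. If $B\le vN/2$ at time $0$, then for every integer $k\ge1$ the network $C\delta$-oscillates on $[0,k/J]$ with probability at least $1-4ke^{-c_*\Lambda N}$.
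\end{proposition}

\begin{proof}
\emph{Step 1: choice of the constants.} Let $u_*\in(0,1)$ solve $Z(u_*)=\bar Z$. Let $u_0\in(0,1/2)$ be such that
\[
\Gamma\le\bar Z-\Delta/4\ \text{ on }(0,u_0],\qquad\Gamma\ge\bar Z+\Delta/4\ \text{ on }[1-u_0,1).
\]
Put $\delta_1=\delta/22$ and $s_1=4\delta/\Delta\le1$. For $0<\alpha\le\min(1,\Delta/8)$, let
\[
L=2+\frac{8u_0}\Delta+\frac1a\log\Big(1+\frac{2a}\alpha\Big),\qquad c_1=\frac{\delta_1^2}{17L}.
\]
Since $L$ grows only logarithmically as $\alpha\to0$, we can fix $\alpha$ such that
\begin{equation}\label{eq:alpha}
9L\alpha^2\le c_1/4 .
\end{equation}
Let $\delta_2=\min(\delta_1,\alpha/(2C_1))$. Choose $\eps_2$ with $\gamma(L,\eps_2)\le\delta_2$, then $\eps_1$ with $\gamma(s_1,\eps_1)\le\eps_2/4$, and let $v=\eps_1/4$.

An \emph{epoch} consists of a first stage, with horizon $s_1$ and precision $\eps_1$, followed by a second stage, with horizon $L$ and precision $\eps_2$. At the start of each stage we reset the clock and draw a new array of waiting times. The epoch is \emph{good} if $\mathcal G(s_1,\eps_1)$ holds in the first stage and $\mathcal G(L,\eps_2)$ holds in the second. A neuron is \emph{calm} in a stage if it follows $0$ within $\delta_1$.

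In Steps 2 to 4 we consider an epoch that starts with $B\le vN$. We fix an arc achieving $B$, and call $O$ the set of the $B$ neurons outside it.

\emph{Step 2: the first stage concentrates the population.} Let $y$ be the sticky evolution started from $y_i(0)=\psi_i(0)$ for $i\notin O$, and from a point of the arc for $i\in O$. By Lemma~\ref{lem:compress}, $y(s_1)$ is a single cluster, within $C\delta$ of the arc. Let $\phi$ be its position in the frame of the second stage. It depends only on the initial configuration.

If the epoch is good, Proposition~\ref{prop:stability} shows that all but $\eps_2N/4$ neurons start the second stage within $\eps_2$ of $\phi$. So Lemma~\ref{lem:single} applies in the second stage. In addition, by Lemma~\ref{lem:hat}, each typical calm neuron $i\notin O$ moves by at most $C\delta$ during the first stage. It therefore starts the second stage within $C\delta\le u_0$ of $\phi$.

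\emph{Step 3: individual neurons in the second stage.} Assume that the epoch is good, and let $i$ be typical in both stages. Let $x$ be as in Lemma~\ref{lem:single}.

Suppose first that $i\notin O$ is calm in both stages. Then $\|x(0)\|\le u_0$. By \eqref{eq:single} with $\eps'=\delta_1$, the distance $\|x\|$ decreases at speed at least $\Delta/4-C_1\delta_1\ge\Delta/8$ whenever it lies in $(8\delta_1,u_0]$. Hence $\|x(L)\|\le8\delta_1$.

Suppose now that $i\in O$. Shift $x$ by an integer so that $x(0)\in[0,1)$. Let $\sigma(s)=\alpha s$ if $x(0)\ge u_*$, and $\sigma(s)=-\alpha s$ otherwise. This choice depends only on the state at the start of the second stage. Call $i$ \emph{lucky} if it follows $\sigma$ within $\delta_2$ in that stage. If $i$ is lucky and $x(0)\ge u_*$, then \eqref{eq:single} gives
\[
\dot x\ge\alpha/2+a(x-u_*)\qquad\text{while }u_*\le x<1-8\delta_2 .
\]
So $x\ge1-8\delta_2$ at some time not later than $a^{-1}\log(1+2a/\alpha)$. From then on $\|x\|\le8\delta_2$, because on $\{8\delta_2<\|x\|\le u_0\}$ the inward speed is at least $\Delta/4-3\alpha/2>0$. The case $x(0)<u_*$ is symmetric.

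In both situations, Lemma~\ref{lem:hat} shows that $\psi_i(L)$ is within $11\delta_1=\delta/2$ of $\phi+\bar ZL$. Let $B'$ be the value of $B$ at the end of the epoch. By Lemma~\ref{lem:typical}, on a good epoch,
\begin{equation}\label{eq:count}
B'\le\#\{i\in O\text{ not lucky}\}+\sum_{\text{stages}}\#\{i\notin O\text{ not calm}\}+C_\delta\,e^{-\Lambda/2}N,
\end{equation}
where $C_\delta$ depends only on $b$ and $\delta$.

\emph{Step 4: returns outnumber escapes.} By \eqref{eq:upper}, a neuron fails to be calm in a given stage with probability at most $p:=e^{-c_1\Lambda}$. By \eqref{eq:lower} and \eqref{eq:alpha}, a neuron of $O$ is lucky with probability at least $q:=e^{-c_1\Lambda/4}$. Given the past at the start of a stage, these events are independent for different neurons.

Let $\lambda=c_1\Lambda/2\ge1$. We exponentiate \eqref{eq:count}, and average first over the second stage and then over the first. This gives
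\begin{align*}
\E\big[e^{\lambda B'};\text{ good}\big]&\le\big(q+(1-q)e^\lambda\big)^B\,(1+pe^\lambda)^{2N}\exp\big(\lambda C_\delta e^{-\Lambda/2}N\big)\\
&\le\exp\big(\lambda B-qB/2+qvN/8\big).
\end{align*}
The last inequality holds because $pe^\lambda=q^2$ and $\lambda e^{-\Lambda/2}$ are both negligible compared with $q$. Distinguishing the cases $B\ge vN/4$ and $B<vN/4$, we obtain
\begin{equation}\label{eq:drift}
\E\big[e^{\lambda B'};\text{ good}\big]\le e^{\lambda B}+e^{\lambda vN/2}.
\end{equation}

\emph{Step 5: iteration.} Number the epochs from $0$, and let $B_l$ be the value of $B$ at the start of epoch $l$. Let $\mathcal A_l$ be the event that all epochs before $l$ are good and start with $B\le vN$. Put $M_l=\E[e^{\lambda B_l};\mathcal A_l]$. By \eqref{eq:drift},
\[
M_{l+1}+e^{\lambda vN}\,\PP(\mathcal A_l,\ B_l>vN)\le M_l+e^{\lambda vN/2},\qquad M_0\le e^{\lambda vN/2}.
\]
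Summing over $l<k$ and using \eqref{eq:good}, we get
\[
\PP(\mathcal A_k^c)\le(k+1)e^{-\lambda vN/2}+ke^{-c(s_1,\eps_1)\Lambda N}+ke^{-c(L,\eps_2)\Lambda N}\le4ke^{-c_*\Lambda N},
\]
with $c_*=\min\big(c_1v/4,\,c(s_1,\eps_1),\,c(L,\eps_2)\big)$.

Assume that $\mathcal A_k$ holds. The first $k$ epochs cover $[0,k/J]$. At each time of a given stage, all but $\delta N$ neurons have $\psi_j(s)-\bar Zs$ within $C\delta$ of a point that depends only on the stage. This follows from Lemma~\ref{lem:hat} in a first stage, and from Lemma~\ref{lem:single} in a second stage. Since $\psi_j(Jt)-\bar ZJt=\Theta_j(t)-\omega t$, the function $e^{-2\pi\ii\omega t}\OP(t)$ stays within $C\delta$ of a constant of modulus $1$ during each stage, endpoints included. An interval of length $1/J$ meets at most three stages. So the network $C\delta$-oscillates on $[0,k/J]$.
\end{proof}

\subsection{End of the proof}\label{sec:end}

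It suffices to prove Theorem~\ref{th:main result alias}\label{th:main result alias} for small $\delta$, and with $C\delta$ in place of $\delta$. Take $v,c_*$ from Proposition~\ref{prop:trap}, and let $c=c_*/4$ and $\kappa\le c$.

Fix $t\ge J^{-1}e^{\kappa\Lambda N}$. The interval $[t-J^{-1}e^{\kappa\Lambda N},t]$ contains $\lfloor e^{\kappa\Lambda N}/L'\rfloor$ consecutive intervals of length $L'/J$, with $L'$ as in Proposition~\ref{prop:entry}. By that proposition and the Markov property, the probability that none of them ends with $B\le vN/2$ is at most
\[
\exp\big(-\lfloor e^{\kappa\Lambda N}/L'\rfloor\,e^{-\kappa\Lambda N/3}\big)\le e^{-2c\Lambda N}.
\]
At the end of the first interval for which $B\le vN/2$, apply Proposition~\ref{prop:trap} with $k=\lceil2e^{c\Lambda N}\rceil$. The resulting interval of oscillation contains $[t,t+J^{-1}e^{c\Lambda N}]$. The total probability of failure is at most
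\[
e^{-2c\Lambda N}+12e^{-3c\Lambda N}\le e^{-c\Lambda N}.
\]
This proves the first statement. The second one follows from the second part of Proposition~\ref{prop:entry} and from Proposition~\ref{prop:trap}, after decreasing $r$. \qed

\subsection{Proof of Proposition~\ref{prop:async}}

By the Markov property, it is enough to take $t=1/(\delta\beta^2)$. Lemma~\ref{lem:isi} and \eqref{eq:identity} only use that $J$ is small and $\eta\le1$. Here $Jt\le\eps_0/\delta$, so
\[
\Theta_i(t)=\Theta_i(0)+\frac{t+S_i^*(t)}{1+\beta}+O(\eps_0/\delta).
\]
By Kolmogorov's inequality, $\max_{n\le2t+2}|S_i(n)|\le1/\beta$ outside an event of probability $O(\beta^2/\delta)$. In that case $|n_i(t)-t|\le C/(\delta\beta)$. On a window of that size around $t$, the maximum of $|S_i(n)-S_i(\lfloor t\rfloor)|$ has $L^2$ norm $O(\sqrt{\beta/\delta})$. So $S_i^*(t)-S_i(\lfloor t\rfloor)\to0$ in probability as $\eps_0\to0$, uniformly in all other data.

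Up to an error that vanishes in $L^1$ as $\eps_0\to0$, $\OP(t)$ is therefore an average of $N$ independent variables of modulus $1$. Each has a mean of modulus
\[
\big|\E e^{2\pi\ii S_i(\lfloor t\rfloor)/(1+\beta)}\big|=\Big(1+\frac{4\pi^2\beta^2}{(1+\beta)^2}\Big)^{-\lfloor t\rfloor/2}\longrightarrow e^{-2\pi^2/\delta}<\frac\delta2 .
\]
The standard deviation of this average is at most $N^{-1/2}$. \qed

\section{An explicit example}\label{sec:example}

\subsection{A linear drift}
Let $m>1$ and $T=\log\frac m{m-1}$. After a change of time unit, the drift $m-x$ of \cite[Section~4]{CTV2} becomes $b(x)=T(m-x)$, which satisfies Assumption~\ref{as:b}. We find
\[
Z(u)=\frac{e^{Tu}}{Tm},\qquad a=\frac1m,\qquad\omega=\frac1{1+\beta}+J\,\frac{2m-1}{2Tm(m-1)} .
\]
Proposition~\ref{prop:async} and Theorem~\ref{th:main} show that the finite network passes from asynchrony to nearly complete synchrony at the scale $J\asymp\beta^2$. This is the scale of the Hopf points constructed in \cite{CTV2}.

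The oscillation is faster than the mean-field equilibrium. Indeed, the firing rate $\nu$ of an equilibrium of \eqref{eq:MV} solves $1/\nu=\beta+\int_0^1dx/(b(x)+J\nu)$. For $J\le\beta$ this gives
\[
\nu=\frac1{1+\beta}+J\int_0^1Z+O(J\beta),\qquad\text{while}\qquad\frac{\bar Z}{\int_0^1Z}=\frac T2\coth\frac T2>1 .
\]

\subsection{A sparse network}
Let $W$ be the adjacency matrix of a uniformly chosen $k$-regular graph on $N$ vertices, divided by $k$. By Friedman's theorem \cite{Fri}, $\varrho\le3/\sqrt k$ with probability tending to $1$ as $N\to\infty$. Fix $\beta$ and $J$ as in Assumption~\ref{as:regime}, and fix $k\ge9e^{2\Lambda}$. Theorem~\ref{th:main} then applies to almost all large $k$-regular graphs. The stationary network thus oscillates even though each neuron has a bounded number of neighbors, a situation which \eqref{eq:MV} does not describe.

\end{document}
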